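\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[letterpaper,hmargin=1.1in,vmargin=1.0in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\title{Sections and the Conjugacy Problem for\\Postcritically Finite Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We construct a postcritically finite rational map whose iterated monodromy group has unsolvable conjugacy problem. This answers a question of Bartholdi, Grigorchuk and Nekrashevych in the negative. The group is three-generated, contracting and regular branch, and its order problem is also unsolvable. In any finitely generated contracting regular branch group, an element has finite order exactly when it is conjugate to a certain fixed power of itself. We build a family of rational maps whose groups are of this kind, and choose one in which passing to sections runs a universal program. Two conjectures concern polynomials and hyperbolic maps.
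\end{abstract}

\section{The discrete action and the conjugacy problem}

Fix a rational map $f\in\mathbb C(z)$ of degree $d\geq2$ whose postcritical set $P$ is finite (a PCF map). Loops in the complement of $P$ permute the iterated preimages of a base point. The resulting group of automorphisms of the $d$-ary rooted tree is the iterated monodromy group $\Gamma=\IMG(f)$. It is finitely generated and contracting, so its word problem is solvable \cite[Theorem 6.4.4 and Section 2.13]{nek-book}. Bartholdi, Grigorchuk and Nekrashevych asked whether all these groups have solvable conjugacy problem \cite{bgn}. They do not.

\begin{theorem}\label{thm:main}
There is a rational map with exactly four postcritical points whose iterated monodromy group $\Gamma$ has unsolvable conjugacy problem. The group is three-generated and regular branch over its commutator subgroup. There is also no algorithm that decides whether a given element of $\Gamma$ has finite order.
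\end{theorem}

For contracting groups, the earlier results on conjugacy are positive. They cover Grigorchuk groups (Leonov and Rozhkov \cite{leonov,rozhkov}), a wider class of branch groups (Grigorchuk--Wilson \cite{gw}), and $\IMG(z^2-1)$ (Grigorchuk--\.Zuk \cite{gz}). \v Suni\'c--Ventura found automaton groups with unsolvable conjugacy problem \cite{sv}, but these contain nonabelian free groups and so are not contracting \cite{nek-free}. Gillibert \cite{gillibert} and Bartholdi--Mitrofanov \cite{bm} found automaton groups with unsolvable order problem. The latter authors give contracting examples, and we borrow their idea of storing a counter in an exponent. Their groups are not constructed from rational maps, whose recursions must come from a covering of the sphere with no Thurston obstruction. We know of no earlier contracting group with unsolvable conjugacy problem.

Our proof of branching draws on Peng's study of the constraints among the child sections of an element \cite{peng}. He shows that a meridian whose lift is supported in one child can make these constraints finite in number, and he extracts arithmetic information from the conjugacy of a meridian to one of its powers \cite[Theorems 3.1 and 2.1]{peng}. We adapt the first device, and our test for finite order resembles the second. A power of a meridian supported on three children allows us to prescribe sections freely in a subgroup of finite index. With that freedom, conjugacy to a power detects whether a computation halts.

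\subsection{Sections and first returns}

Groups act on the right on the tree of words over an alphabet $X$ of $d$ letters, which we call \emph{strands}. The section of $g$ at a vertex $u$ is $g|_u$, so $(gh)|_u=g|_u\,h|_{u^g}$. An element is \emph{rooted} if its sections at all strands are trivial. Write $\St(n)$ for the stabilizer of level $n$ and $\psi:\St(1)\to\Gamma^d$ for the section map.

A self-similar group $\Gamma$ is \emph{contracting} if some finite set $\N\subset\Gamma$ contains all sufficiently deep sections of each element. A level-transitive self-similar group is \emph{regular branch} over a normal subgroup $K$ if $K$ has finite index and
\begin{equation}\label{eq:branch}
 K^d\leq\psi(K\cap\St(1)).
\end{equation}

If a vertex $u$ lies on a cycle of $g$ of length $\ell$, call $g^\ell|_u$ the \emph{first return} of $g$ at $u$. The first returns along one cycle are conjugate, and a first return of a first return is again a first return of $g$. Taking $u$ over the strands gives
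\begin{equation}\label{eq:order}
 \ord g=\lcm_u\bigl(\ell_u\cdot\ord(g^{\ell_u}|_u)\bigr),
\end{equation}
where $\ell_u$ is the length of the cycle through $u$ and infinite values are allowed.

\subsection{Conjugacy to a power}

The next proof lifts a conjugator cycle by cycle, as in \cite{gw}. Its second half uses Nekrashevych's argument for the polynomial growth of orbits \cite[Section 2.13]{nek-book}.

\begin{proposition}\label{prop:power}
Let $\Gamma$ be finitely generated, contracting, and regular branch over $K$. There is an integer $k\geq2$ such that an element $g\in\Gamma$ has finite order if and only if it is conjugate in $\Gamma$ to $g^k$.
\end{proposition}
\begin{proof}
Enlarge $\N$ to contain $1$ and a symmetric generating set. Choose $k\geq2$ so that $k-1$ is divisible by $d!\,[\Gamma:K]$ and by the order of every torsion element of $\N$.

For any $g$, the power $g^{k-1}$ fixes every strand. Its section at $u$ is the first return at $u$ raised to the power $(k-1)/\ell_u$, and therefore lies in $K$. Pick one strand $u$ on each cycle of $g$. Suppose that its first return $h$ satisfies $x_u^{-1}hx_u=h^k$ for some $x_u\in K$. Extend along the cycle by
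\begin{equation}\label{eq:lift}
 x_{y^g}=(g|_y)^{-1}\,x_y\,g^k|_y=(g|_y)^{-1}\bigl(x_y\,g^{k-1}|_y\bigr)\,g|_y .
\end{equation}
Every $x_y$ lies in $K$. After a full turn the formula gives $h^{-1}x_uh^k=x_u$, so the definition is consistent. By \eqref{eq:branch} some $x\in K\cap\St(1)$ has these sections, and \eqref{eq:lift} says that $x^{-1}gx=g^k$.

Now let $g$ have finite order. Its first returns at all levels have finite order and are sections of finitely many powers of $g$. At a sufficiently deep level they all lie in $\N$, and so satisfy $h^k=h$. Start there with the trivial conjugator and apply the preceding paragraph one level at a time. This conjugates $g$ to $g^k$.

Conversely, suppose that $x^{-1}gx=g^k$. Then $g^{ki+c}=x^{-1}g^ixg^c$, so there is a constant $C$ such that $g^i$ has word length at most $Cn$ whenever $0\leq i<k^n$. Choose $n_0$ so that all level-$n_0$ sections of products of two elements of $\N$ lie in $\N$. By induction, an element of length at most $2^s$ has all its level-$sn_0$ sections in $\N$. A given vertex therefore has at most $d^{sn_0}|\N|$ images under such elements, a bound polynomial in $2^s$. A cycle of $g$ of length at least $k^n$ would give $k^n$ images under elements of length at most $Cn$. This is impossible for large $n$. The cycle lengths of $g$ on the tree are thus bounded, and $g$ has finite order.
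\end{proof}

The distinction is invisible at finite levels. Reading \eqref{eq:lift} modulo level stabilizers shows inductively that every $g$ is conjugate to $g^k$ in each $\Gamma/\St(n)$, and hence in the closure of $\Gamma$.

\section{Nested circles and a branch example}\label{sec:map}

We now build rational maps from combinatorial data. One curve will have many preimages parallel to itself, as in the maps studied by Cui--Peng--Tan \cite{cpt}. Powers of meridians will move strands between these preimages. Hlushchanka--Meyer use such powers to steer paths through a tiling \cite{hm}.

\paragraph{Diagrams.}
Take an even integer $r\geq2$ and an integer $D>r$. The \emph{main strands} are the pairs $(i,x)$ with $1\leq i\leq r$ and $0\leq x<D$. Those with first coordinate $i$ form the \emph{circle} $C_i$. A \emph{diagram} consists of two involutions $\hat\beta,\hat\mu$ of the main strands and four marked main strands $v,u_1,u_2,y_0$, subject to the following conditions.
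\begin{itemize}
\item Each pair exchanged by $\hat\beta$ lies in $C_{2i-1}\cup C_{2i}$ for some $i$. Each pair exchanged by $\hat\mu$ lies in $C_{2i}\cup C_{2i+1}$ for some $1\leq i<r/2$.
\item Any two consecutive circles are joined by an exchanged pair.
\item The strand $v$ is on $C_1$, the strands $u_1\neq u_2$ are on $C_r$, and $\hat\beta$ fixes $y_0$.
\end{itemize}
No planarity is required of the pairs. Fix a power of two $j>D$.

\paragraph{The covering.}
On the target sphere, take an arc $\Lambda$ through four points $p_1,q_1,q_2,p_2$ in this order, with ends $p_1,p_2$. Let $P$ consist of these points. Take the dual rose, with a base point $o$ and three simple loops $m_1,a,m_2$. They cross the subarcs $[p_1,q_1]$, $[q_1,q_2]$, $[q_2,p_2]$ once each, and have $p_1,q_1,p_2$ respectively on their left. Thus $m_1$ lies to the left of $a$ and $m_2$ to its right. Draw a labelled graph $\Theta$ on a second sphere in four steps.
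\begin{enumerate}
\item Draw $C_1,\ldots,C_r$ concentrically from the inside out, with $a$-edges from $(i,x)$ to $(i,x+1\bmod D)$. Orient the odd circles counterclockwise and the even ones clockwise. The edge leaving $(i,D-1)$ is the \emph{carry edge}. Place all carry edges across one ray. The annulus between $C_{2i-1}$ and $C_{2i}$ is then to the right of both circles, and the other complementary regions are to the left of theirs.

\item In each right annulus, avoiding the ray, draw a simple $m_2$-cycle of length $4j^2$ with an empty disk on its left. Let it touch the boundary exactly at the strands moved by $\hat\beta$. Number those strands $h=0,1,\ldots$ in the order in which the cycle meets them, and put the $h$th at position
\[
 j(2h+\eta_h)+\kappa_h
\]
on the cycle. Here $0\leq\kappa_h<j$ is a label shared by the two members of a pair and by no other pair, while $\eta_h$ is $0$ for one member and $1$ for the other. There are at most $D<j$ pairs, so the positions increase with $h$ and stay below $4j^2$. The remaining vertices of the cycle are new. In each left annulus do the same with $m_1,\hat\mu,2j$ in place of $m_2,\hat\beta,j$.

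\item Attach a small $m_2$-cycle $(y_0,y_1,y_2)$ to the right of the circle through $y_0$, with two new vertices. Outside $C_r$, draw an $m_1$-cycle of length two through $u_1,u_2$. Both cycles avoid the ray and have empty disks on their left.

\item Give each vertex a small loop for each label it still lacks, placed as in the rose. At a new vertex of an $m_1$-cycle, for example, this means an $a$-loop with an $m_2$-loop inside it.
\end{enumerate}
Call the new vertices \emph{auxiliary strands}, and let $X$ be the set of all vertices. At each vertex the six edge ends have the same labels, directions and cyclic order as at $o$. Since $\Theta$ is connected, its faces are disks. The covering of the rose by $\Theta$ therefore extends to an orientation-preserving branched covering of spheres, with one preimage of $P$ in each face and no critical values outside $P$.

Mark four of these preimages. Take $p_1$ inside the $m_1$-loop at $v$, and $p_2$ inside the $m_1$-cycle through $u_1,u_2$. Take $q_1$ in the face inside $C_1$ that borders its carry edge, and $q_2$ in the face outside $C_r$ that borders its carry edge. Join $p_1$ to $q_1$ by the lift of $[p_1,q_1]$ that crosses the loop at $v$. Join $q_1$ to $q_2$ along the ray, and $q_2$ to $p_2$ across one edge of the two-cycle. Identify the two spheres by an orientation-preserving homeomorphism that carries this marked arc to $\Lambda$. The result is a branched self-covering $f$ with
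\[
 p_2\mapsto p_1\mapsto p_1,\qquad q_2\mapsto q_1\mapsto q_1 ,
\]
whose local degree at $q_1$ is $D$. The points $p_1,p_2$ are critical values by step 3. So is $q_2$, because the face of the first annulus met by the ray has two carry edges on its boundary. Thus the postcritical set is exactly $P$.

\paragraph{The recursion.}
Connect $o$ to every strand within the disk complementary to $\Lambda$. The generators of $\Gamma=\IMG(f)$ permute the strands along the edges of $\Theta$, and their sections record the crossings of these edges with $\Lambda$ \cite[Proposition 5.2.2]{nek-book}. The table lists every section that is not the empty word, both for the generators and for the powers
\[
 \beta=m_2^{\,j},\qquad \mu=m_1^{\,2j}.
\]
\begin{center}
\small
\begin{tabular}{@{}ll@{}}
\toprule
Element & Sections\\
\midrule
$a$ & $a^{(-1)^{i-1}}$ at $(i,D-1)$, for $1\leq i\leq r$\\
$m_1$ & $m_1$ at $v$, and $m_2$ at one of $u_1,u_2$\\
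$m_2$ and $\beta$ & none\\
$\mu$ & $\mu$ at $v$, and $\beta$ at both $u_1$ and $u_2$\\
\bottomrule
\end{tabular}
\end{center}
The element $\mu$ fixes $v,u_1,u_2$. The positions chosen in step 2 make $\beta$ and $\mu$ imitate $\hat\beta$ and $\hat\mu$, with a delay.
\begin{itemize}
\item[(D)] If $\beta$ fixes a main strand, so does $\hat\beta$. If $\beta$ moves a main strand $y$, the next main strand on its $\beta$-orbit is $y^{\hat\beta}$, reached after an odd number of steps. The strands in between are fixed by $a$ and $\mu$, with trivial sections. The same holds with the roles of $\beta$ and $\mu$ exchanged.
\end{itemize}
Indeed, on a cycle from step 2 the orbits of $\beta$ are the residue classes modulo $j$. They have even length. A class contains either no main strand or exactly one pair, whose positions differ by an odd multiple of $j$. The strand $y_0$ returns to itself after three steps. The argument for $\mu$ is the same.

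\begin{theorem}\label{thm:rational}
For every diagram, $f$ is combinatorially equivalent to a rational map.
\end{theorem}
\begin{proof}
The orbifold is hyperbolic, since it has four singular points and $q_1$ has infinite weight. With four postcritical points, every multicurve is a single curve. By Thurston's theorem \cite[Theorem 1]{dh}, it suffices to show that each essential simple closed curve $\gamma$ in the complement of $P$ satisfies
\[
 \sum_{\gamma'}\frac1{\deg(f:\gamma'\to\gamma)}<1,
\]
where $\gamma'$ runs over the components of $f^{-1}(\gamma)$ isotopic to $\gamma$ relative to $P$. The essential preimages of $a$ are the $r$ circles, so for $\gamma=a$ the sum is $r/D<1$.

For the other curves we use an invariant arc, following Pilgrim--Tan \cite{pt}. Put $\gamma$ in minimal position with $e=[p_1,q_1]$ and with $a$. It meets $e$ in $s\geq1$ points and $a$ in $2s$ points. Since $f$ maps $e$ homeomorphically onto itself, the whole preimage of $\gamma$ meets $e$ in $s$ points. Hence at most one component $\gamma'$ is isotopic to $\gamma$. Such a component meets each of the $r$ circles at least $2s$ times. It meets $f^{-1}(a)$ exactly $2s\deg(f|_{\gamma'})$ times, so its degree is at least $r$. The sum is at most $1/r$.
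\end{proof}

Combinatorial equivalence preserves the tree action, and contraction does not depend on the connecting paths \cite[Sections 2.11 and 6.5]{nek-book}. So $\Gamma$ is the iterated monodromy group of a PCF rational map, and the recursion above is contracting.

\begin{theorem}\label{thm:branch}
For every diagram, $m_1$ and $m_2$ have finite order, and $\Gamma$ is regular branch over $K=[\Gamma,\Gamma]$.
\end{theorem}
\begin{proof}
The element $m_2$ is rooted, so it has finite order. Let $E$ be divisible by $2\ord m_2$ and by all cycle lengths of $m_1$ on $X$. Then $m_1^E$ fixes every strand, has section $m_1^E$ at $v$, and has no other nontrivial section. By induction it fixes every level, so it is trivial.

As $4j^2\equiv1\pmod3$, the power $t=m_2^{4j^2}$ is the rooted three-cycle $(y_0\,y_1\,y_2)$. The subgroup $\Gamma_0=\langle a,m_1,m_2t^{-1}\rangle$ fixes $y_1$ and $y_2$ with trivial sections. Its Schreier graph on the other strands stays connected when the edges crossing $\Lambda$ are deleted. Each of $a,m_1,m_2$ occurs as the section along a deleted edge. By choosing a suitable path, we therefore find for any $x\in\Gamma$ and any strand $y\notin\{y_1,y_2\}$ an element $h\in\Gamma_0$ with $y_0^h=y$ and $h|_{y_0}=x$. The conjugate $h^{-1}th$ acts on the strands as $(y\,y_1\,y_2)$. Its sections are $x^{-1}$ at $y$ and $x$ at $y_2$, and are trivial elsewhere.

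With $x=1$ these conjugates generate the rooted alternating group on $X$. With $y=y_0$, the commutator $h^{-1}tht^{-1}$ fixes every strand and has sections $x^{-1}$ and $x$ at two of them. Conjugating by the alternating group, we see that $\psi(K\cap\St(1))$ contains every tuple with entries $x,x^{-1}$ in two arbitrary places and $1$ elsewhere. The commutator of $(x,x^{-1},1,1,\ldots)$ and $(x',1,x'^{-1},1,\ldots)$ is $([x,x'],1,1,\ldots)$. This proves \eqref{eq:branch}.

Finally, $a^D$ fixes every strand. Its section is $a$ on the odd circles, $a^{-1}$ on the even circles, and trivial on the auxiliary strands. Since $r$ is even, $a^D$ is a product of the elements just found and lies in $K$. All three generators have finite order in the abelian group $\Gamma/K$, which is therefore finite.
\end{proof}

\section{A halting criterion}

A finite list of positive rational numbers defines a partial map $T$ on the positive integers. To find $T(n)$, multiply $n$ by the first entry for which the product is an integer. If there is no such entry, $T(n)$ is undefined. We say that $n$ \emph{halts} if some iterate $T^i(n)$ is undefined. Conway showed that such lists simulate all register machines \cite{conway}. In particular there is a list for which the set of halting integers is not recursive. Fix one.

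Choose a prime $\pi$ dividing none of the numerators and denominators. Call $n$ \emph{admissible} if $\pi\nmid n$. Factors of $\pi$ do not affect halting, so halting is undecidable for admissible integers, and $T$ preserves admissibility. Let $Q$ be $\pi$ times the product of the denominators. An admissible $n$ has the form $n=Qn'+\rho$ with $0<\rho<Q$, and $\rho$ determines which entry $\phi$ applies, if any. Let $R\subseteq\{1,\ldots,Q-1\}$ be the set of residues for which one does. For $\rho\in R$ we have
\begin{equation}\label{eq:T}
 T(Qn'+\rho)=\alpha_\rho n'+c_\rho,\qquad \alpha_\rho=Q\phi,\quad c_\rho=\rho\phi,
\end{equation}
with integers $0<c_\rho<\alpha_\rho$.

\begin{theorem}\label{thm:halt}
There are a diagram and an integer $B$ such that, for admissible $n$, the element
\[
 g_n=a^{Bn}\,\beta\,a^{-Bn}\,\beta\,\mu
\]
has finite order if and only if $n$ halts.
\end{theorem}
\begin{proof}
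Appendix~\ref{app:wires} constructs the diagram and computes the first returns of $g_n$ at the strands, with the following result.
\begin{itemize}
\item[(a)] If $T(n)$ is defined, then $g_n$ has one cycle of length at least two with first return conjugate to $g_{T(n)}$. All other cycles have trivial first returns.
\item[(b)] If $T(n)$ is undefined, each first return is trivial or conjugate to $\beta$ or $\mu$.
\end{itemize}
In case (b), $g_n$ has finite order by \eqref{eq:order} and Theorem~\ref{thm:branch}. In case (a), the same formula shows that $g_n$ has finite order exactly when $g_{T(n)}$ does, and then $\ord g_n\geq2\ord g_{T(n)}$. If $n$ halts, backward induction along its orbit gives finite order. If it does not, a finite order of $g_n$ would be at least $2^i$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the diagram of Theorem~\ref{thm:halt}. By Theorems~\ref{thm:rational} and~\ref{thm:branch}, its group is the iterated monodromy group of a rational map with four postcritical points and is regular branch over its commutator subgroup. Let $k$ be given by Proposition~\ref{prop:power}. For admissible $n$,
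\[
 n\text{ halts}\iff g_n\text{ has finite order}\iff g_n\text{ is conjugate to }g_n^k .
\]
The integers $B,j,k$ are fixed, so words for $g_n$ and $g_n^k$ in $a,m_1,m_2$ are computable from $n$. An algorithm for either the order problem or the conjugacy problem would decide halting.
\end{proof}

The word problem in this group is solvable. It follows that no computable function of word length bounds the orders of its torsion elements, or the lengths of shortest conjugators between conjugate elements.

\section{Two conjectures}

\begin{conjecture}
The iterated monodromy group of every PCF polynomial has solvable conjugacy problem.
\end{conjecture}

Our method cannot give a polynomial counterexample. The groups of polynomials are generated by bounded automata \cite[Section 6.10]{nek-book}, and for these the order problem is solvable \cite{bbsz}. In our example the first returns can grow without bound, because one cycle collects powers of $a$ from many parallel circles.

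\begin{conjecture}
Some hyperbolic PCF rational map has an iterated monodromy group with unsolvable conjugacy problem.
\end{conjecture}

The maps of Section~\ref{sec:map} are not hyperbolic, since the postcritical fixed point $p_1$ is repelling. This point makes $\mu$ a section of itself, and so passes the program from each level to the next. A hyperbolic example would need another way to do this.

\appendix
\section{The calculation for the halting example}\label{app:wires}

\paragraph{Slots and layers.}
Put
\[
 r=2Q\max_{\rho\in R}\alpha_\rho,\qquad B=10Qr,\qquad D=BQ .
\]
The shift $x\mapsto x+B$ splits each circle into $B$ orbits of $Q$ strands, which we call \emph{slots}. In each slot we will choose a \emph{base strand} $z$. It is either the strand with the smallest coordinate, and then $\theta(z)=0$, or the one with the largest, and then $\theta(z)=1$. For $\tau\in\Z/Q\Z$, \emph{layer} $\tau$ consists of the base strands shifted by $B\tau$. Each layer has one strand in every slot, and we use this to identify it with the set of base strands.

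Let $n=Qn'+\rho$ with $0<\rho<Q$. Then $a^{Bn}$ carries layer $\tau$ to layer $\tau+\rho$, preserving slots. Starting from a base strand $z\in C_i$, it crosses the carry edge $n'+\theta(z)$ times. Its section at $z$ is thus $a^{\omega(z)}$, where
\begin{equation}\label{eq:weight}
 \omega(z)=(-1)^{i-1}\bigl(n'+\theta(z)\bigr).
\end{equation}

\paragraph{The wires.}
Reserve four slots with $\theta=0$, with base strands $u_1,u_2\in C_r$ and $v,v'\in C_1$. For each $\rho\in R$ we draw an abstract simple path $W_\rho$ on the base strands, called a \emph{wire}. Its edges are alternately \emph{moving} and \emph{fixed}. Apart from the four reserved strands, each vertex is taken from a slot that no wire has used before. There are two kinds of step.
\begin{itemize}
\item A \emph{transfer} is a moving edge within the current circle, followed by a fixed edge to an adjacent circle.
\item A \emph{zigzag} starts on an even circle $C_{2i}$. It is a moving edge to $C_{2i-1}$, followed by a fixed edge back to $C_{2i}$.
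\end{itemize}
The wire starts at $u_1$ and descends to $C_1$ by transfers. On the way it makes $B\alpha_\rho/2$ zigzags, at most $B/(2Q)$ from each even circle. The choice of $r$ allows this many. Next come a moving edge to $v$ and the fixed edge $vv'$. The wire then ascends to $C_r$ by transfers and ends with a moving edge to $u_2$.

The moving edges of the zigzags have $B\alpha_\rho$ endpoints. Give $\theta=1$ to exactly $Bc_\rho$ of them, excluding $u_1$. This is possible because $c_\rho<\alpha_\rho$. All other slots get $\theta=0$. A wire uses at most $4+B/(2Q)$ slots on each circle, so all wires together use fewer than $4Q+B/2<B$. There is therefore enough room, and we can take $y_0$ in an unused slot.

The fixed edges of all the wires form a matching. Let $\hat\mu$ act on layer $0$ by those fixed edges that join some $C_{2i}$ to $C_{2i+1}$, and let it fix all other strands. Let $M_0$ consist of the remaining fixed edges. For $\tau\in R$ let $M_\tau$ be the set of moving edges of $W_\tau$, and for other nonzero $\tau$ let it be empty. Let $\hat\beta$ act on layer $\tau$ by the matching $M_\tau$. These data satisfy the conditions for a diagram.

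For $\tau\neq\tau'$, every component of the multigraph $M_\tau\cup M_{\tau'}$ is a path. If one index is zero, each component is a single edge or lies in one wire. If neither is zero, each edge has an unreserved endpoint, which lies on no other edge.

\paragraph{Removing the delays.}
Follow a strand through repeated copies of the five factors $a^{Bn},\beta,a^{-Bn},\beta,\mu$. Up to conjugacy, its first return is the product of the sections met along the closed trajectory. This product is trivial if the trajectory never meets a main strand.

Suppose that a trajectory leaves the main strands at one of the two occurrences of $\beta$. By (D), only $\beta$ moves it until it comes back, and it meets only trivial sections. The number of steps is odd, so it comes back at the same occurrence of $\beta$, in a later copy. The same applies to $\mu$. We may therefore replace $\beta$ and $\mu$ by $\hat\beta$ and $\hat\mu$ on the main strands, keeping the sections of $\mu$ at $v,u_1,u_2$. This leaves the products unchanged and can only shorten the cycles. It remains to alternate
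\[
 U=a^{Bn}\hat\beta a^{-Bn}\qquad\text{and}\qquad V=\hat\beta\hat\mu .
\]

\paragraph{The first returns.}
Both $U$ and $V$ preserve each layer. On layer $\tau$, the element $U$ acts by the matching $M_{\tau+\rho}$. Its sections at the two ends of an edge are mutually inverse powers of $a$, and its section at an unmatched strand is trivial.

If $\tau\neq0$, then $V$ acts on layer $\tau$ by $M_\tau$ with trivial sections. Since $\rho\neq0$, the components of $M_\tau\cup M_{\tau+\rho}$ are paths. A closed trajectory crosses each edge of its path once in each direction, so its product is trivial.

On layer $0$, the element $V$ acts by the matching of all fixed edges. It has section $\beta$ at $u_1$ and $u_2$, which it fixes. It has section $\mu$ at $v'$, since $\hat\beta$ sends $v'$ to $v$ before $\hat\mu$ acts. Its other sections are trivial. If $\rho\notin R$, then $U$ is trivial on this layer, and each product is $1$, $\beta$ or $\mu$. This proves (b).

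If $\rho\in R$, then $U$ acts on layer $0$ by the moving edges of $W_\rho$. Trajectories off this wire have trivial products. The vertices of the wire form one cycle of $UV$, of length at least two, which runs from $u_1$ to $u_2$ and back. A moving edge traversed from $z$ to $z'$ contributes $a^{\omega(z)-\omega(z')}$. By \eqref{eq:weight}, this is trivial for the edges within a circle, whose endpoints have $\theta=0$. On the way out, a zigzag contributes the exponent $-2n'-\theta(z)-\theta(z')$. By \eqref{eq:T}, these exponents add up to
\[
 -B\alpha_\rho n'-Bc_\rho=-BT(n).
\]
After the zigzags the trajectory passes from $v$ to $v'$ and reaches $u_2$, where it collects $\beta$. On the way back it collects $\mu$ in passing from $v'$ to $v$, then $a^{BT(n)}$ from the zigzags, and finally $\beta$ at $u_1$. The product is
\[
 a^{-BT(n)}\,\beta\,\mu\,a^{BT(n)}\,\beta ,
\]
a cyclic rotation of $g_{T(n)}$. This proves (a).

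\end{document}
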